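\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorem1}{Theorem \ref{T1}}
\newtheorem*{theorem2}{Theorem \ref{T2}}
\newtheorem*{theorem3}{Theorem \ref{T3}}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fix}{\operatorname{Fix}}

\begin{document}

\title{Hyperbolic 3--manifolds without the 4--plane property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_n$ be the result of $n$--surgery on the figure-eight knot. We show that, for all but finitely many integers $n$, the hyperbolic manifold $M_n$ contains no $\pi_1$--injective surface with the 4--plane property. More generally, every action of $\pi_1(M_n)$ on a CAT(0) cube complex of dimension at most three has a global fixed point. These appear to be the first closed hyperbolic 3--manifolds shown to lie outside the scope of the rigidity theorem of Hass and Scott.
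\end{abstract}

\subjclass[2020]{57K32; 20F65, 57K35}
\keywords{3--manifold, immersed surface, 4--plane property, cube complex, fixed point}

\maketitle

\section{Introduction}

Waldhausen \cite{Wa} used embedded incompressible surfaces to show that a closed Haken 3--manifold is determined by its fundamental group. Many hyperbolic 3--manifolds contain no such surface. The first examples were found by Thurston \cite{Th}, who proved that all but finitely many surgeries on the figure-eight knot are hyperbolic and non-Haken. It is then natural to look for immersed surfaces that are nearly embedded.

Let $F$ be a closed $\pi_1$--injective immersed surface, other than $S^2$ or $P^2$, whose preimage in the universal cover is a union of embedded planes. One says that $F$ has the \emph{$k$--plane property} if no $k$ of these planes meet pairwise. Hass and Scott \cite{HS} extended Waldhausen's theorem to manifolds containing a surface with the 4--plane property and a further property, the 1--line property. Aitchison and Rubinstein \cite{AR} found such surfaces in every manifold with a nonpositive cubing. By Kahn and Markovic \cite{KM} and Rubinstein and Sageev \cite{RS}, every closed hyperbolic 3--manifold contains a surface with the $k$--plane property for some $k$. To our knowledge, it has remained open whether one can always take $k=4$. We show that one cannot. Throughout the paper, $M_n$ is the manifold obtained by surgery on the figure-eight knot with integer coefficient $n$. It is hyperbolic if $|n|\ge5$.

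\begin{thm}\label{T1}
For all but finitely many integers $n$, the manifold $M_n$ contains no closed $\pi_1$--injective surface with the 4--plane property.
\end{thm}

The closest earlier result is due to Li \cite{Li}. He proved that, if a knot exterior contains no closed essential embedded surface, then its surfaces with the 4--plane property have only finitely many boundary slopes. He deduced that only finitely many of its fillings have nonpositive cubings. This argument controls the surfaces that meet the core of the filling, and the surfaces of a cubing cannot all miss the core. It does not apply to closed immersed surfaces in the exterior, although some of these survive in almost every filling of a hyperbolic knot exterior \cite{CL,Li2}.

Such surfaces are a real obstacle, and the analogue of Theorem~\ref{T1} does not hold under Li's hypotheses alone, although it is invoked in that generality in the proof of \cite[Theorem 5.1]{KO}. For certain twist knots, infinitely many surgeries have a Haken 3--fold cover \cite{MMZ}, and an incompressible surface in such a cover projects to a surface with the 4--plane property.

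By Sageev's construction \cite{Sa}, a surface with the 4--plane property gives an action without a global fixed point on a CAT(0) cube complex of dimension at most 3. So Theorem~\ref{T1} is a consequence of the next theorem. Actions are by cubical automorphisms. They need not be proper or cocompact, and the complex need not be locally finite.

\begin{thm}\label{T2}
For all but finitely many integers $n$, every action of $\pi_1(M_n)$ on a CAT(0) cube complex of dimension at most 3 has a global fixed point.
\end{thm}

In particular, every map from such an $M_n$ to a nonpositively curved cube complex of dimension at most 3 is null-homotopic. Some bound on the dimension is needed, since these groups act properly and cocompactly on CAT(0) cube complexes \cite{BW}. Other cubulated groups with fixed point properties of this kind are known \cite{Ge}, but we know of no earlier example among closed hyperbolic 3--manifold groups, even in dimension 2.

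The main new step deals with the surfaces that miss the core.

\begin{thm}\label{T3}
Let $n$ be any integer, and let $\pi_1(M_n)$ act on a CAT(0) cube complex of dimension at most 3. If the element represented by the core of the filling fixes a point, then so does $\pi_1(M_n)$.
\end{thm}

The proof rests on a comparison of two angles. In a 3--dimensional cube complex, a direction far from all the directions fixed by an elliptic isometry is turned through at least $\pi/3$. In the figure-eight knot complement, every ideal triangle has one side carried to another by a meridian, and this forces some direction to be turned through at most $\pi/3$. We handle the fixed directions by minimizing an energy, in the spirit of the nonlinear versions of Garland's method \cite{IN}. This occupies sections \ref{S2} to \ref{S4}.

In sections \ref{S5} to \ref{S7} we show that the core does fix a point when $|n|$ is large. This is a cubical counterpart of Li's theorem, and we follow his plan: a limit of the ``cross disks'' of Choi and Li, a contradiction from holonomy, and Hatcher's intersection trick \cite{Ha}. The surfaces dual to a cubical action need not be $\pi_1$--injective, so we give a direct proof in terms of sets of cusps. It uses compactness, and it does not identify the exceptional integers. We make no claim about non-integral surgeries.

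\section{The cusp picture}\label{S2}

Let $N$ be the exterior of the figure-eight knot and let $\Gamma=\pi_1(N)$. Thurston's decomposition of the knot complement \cite[Chapters 1, 3 and 4]{Th} lifts to the tessellation $\mathcal T$ of $\mathbb H^3$ by regular ideal tetrahedra. Let $\C$ be the set of vertices of $\mathcal T$, which we call \emph{cusps}. The group $\Gamma$ acts transitively on $\C$. It acts freely, with two orbits, on the edges and on the tetrahedra.

We use the usual normalization in the upper half-space. The point $\infty$ is a cusp, and its neighbors form the triangular lattice $L=\Z[e^{\pi i/3}]$. Its stabilizer $P$ is generated by the meridian $\mu(z)=z+1$ and the longitude $\lambda(z)=z+2\sqrt3\,i$. \emph{Row} $r$ of $L$ is the set of points with imaginary part $r\sqrt3/2$. Thus $P$ has four orbits on $L$, given by $r$ mod 4, and they correspond to the four ends of the two edges of $\mathcal T/\Gamma$. For $x=g\infty$ we put $\mu_x=g\mu g^{-1}$ and $L_x=gL$. The rows of $L_x$ are the orbits of $\mu_x$.

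We need two features of Thurston's gluing. The two orbits of edges can be called \emph{even} and \emph{odd} in such a way that:
\begin{itemize}
\item[(i)] for $y\in L$, the edge $[\infty,y]$ has the parity of the row of $y$;
\item[(ii)] in each tetrahedron, the edges of each parity form a path of length 3.
\end{itemize}

\begin{lemma}\label{L21}
\begin{enumerate}
\item Every face of $\mathcal T$ has the form $\{x,y,\mu_xy\}$. In a face of this form, the two edges at $x$ have one parity and the third edge has the other.
\item If $y'\in L$ is adjacent to both $y\in L$ and $\mu y$, then $[y',y]$ and $[y',\mu y]$ have opposite parities.
\item The link of an edge $[x,y]$ is a hexagon, in which $\{\mu_x^{\pm1}y\}$ and $\{\mu_y^{\pm1}x\}$ are different pairs of opposite vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
By (ii), exactly two edges of each face have the same parity. By (i), two adjacent points of $L$ are joined to $\infty$ by edges of equal parity exactly when they lie in one row. This gives (1). In (2), the other four edges of the tetrahedron $\{\infty,y,\mu y,y'\}$ include two of each parity, so (ii) applies. In (3), the edges of equal parity meet at $x$ in the faces $\{x,y,\mu_x^{\pm1}y\}$, and at $y$ in the faces $\{x,y,\mu_y^{\pm1}x\}$.
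\end{proof}

Put $G_n=\pi_1(M_n)=\Gamma/\langle\!\langle\mu^n\lambda\rangle\!\rangle$. We regard an action of $G_n$ as an action of $\Gamma$. Since $n$ is an integer, the image of $P$ in $G_n$ is generated by $\mu$, and $\mu$ represents the core of the filling.

\section{Rotations of links}\label{S3}

In this section $\Sigma$ is a flag complex of dimension at most 2 with the all-right spherical metric, and $g$ is a simplicial automorphism of $\Sigma$. The space of directions at any point of a CAT(0) cube complex of dimension at most 3 is such a complex. Distances in $\Sigma$ are truncated at $\pi$.

We recall some standard facts \cite[Chapters II.1, II.2 and II.5]{BH}. The space $\Sigma$ is CAT(1), so a local geodesic of length at most $\pi$ is a geodesic. If a triangle $w,\xi,\eta$ has perimeter less than $2\pi$, and $\phi=d(w,\xi)$, $\phi'=d(w,\eta)$, then
\begin{equation}\label{Ecos}
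\cos d(\xi,\eta)\le\cos\phi\cos\phi'+\sin\phi\sin\phi'\cos\angle_w(\xi,\eta).
\end{equation}
When $\phi=\phi'$ this reads
\begin{equation}\label{Esin}
\sin\phi\,\sin\tfrac12\angle_w(\xi,\eta)\le\sin\tfrac12d(\xi,\eta).
\end{equation}
A point of $\Sigma$ is a unit vector with nonnegative coordinates indexed by the vertices, whose support spans a simplex. The resulting map to the unit sphere is 1--Lipschitz, so $\cos d(\xi,\eta)\le\xi\cdot\eta$. A full subcomplex is isometrically embedded, because forgetting the other coordinates is a 1--Lipschitz retraction of Euclidean cones.

\begin{lemma}\label{L31}
Suppose that $g$ fixes $w\in\Sigma$, and let $u$ be a direction at $w$ with $\theta=\angle_w(u,gu)<\pi/2$. Then $g$ fixes a direction at $w$ that makes the angle $\theta/2$ with $u$.
\end{lemma}

\begin{proof}
If $w$ is interior to a triangle, then $g$ acts on the circle of directions as the identity, a reflection or a rotation through $\pm2\pi/3$, and the lemma is clear.

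Otherwise the directions at $w$ form a graph with edges of length $\pi/2$ and no circuit shorter than $2\pi$, and $g$ acts simplicially on it. Let $v$ be a vertex nearest to $u$, at distance $s\le\pi/4$. Then $d(v,gv)<\pi$, so $v$ and $gv$ are equal or adjacent. If $gv=v$, then either $gu=u$ or $\theta=2s$, and we are done.

Suppose that an edge $e$ joins $v$ to $gv$. Then $\theta$ equals $\pi/2-2s$, $\pi/2$ or $\pi/2+2s$, according as both, one or neither of $u$ and $gu$ lie in $e$. So $s>0$ and both lie in $e$. Hence $g$ reverses $e$ and fixes its midpoint, which is at distance $\theta/2$ from $u$.
\end{proof}

We call $\xi\in\Sigma$ \emph{remote} if $g$ has no fixed point at distance less than $\pi/2$ from $\xi$.

\begin{lemma}\label{L32}
If $\xi$ is remote, then $d(\xi,g\xi)\ge\pi/3$. Moreover, there are no remote points $\xi$ and $\eta$ with
\[
d(\xi,g\xi)=d(\eta,g\eta)=d(\xi,\eta)=d(g\xi,\eta)=\pi/3.
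\]
\end{lemma}

\begin{proof}
Let $\xi$ be remote and suppose that $d(\xi,g\xi)\le\pi/3$. We first show that $\xi$ lies in a triangle $v_0v_1v_2$, where $v_i=g^iv_0$.

The support of $\xi$ contains no $g$--orbit of vertices, since the barycenter of such an orbit would be a fixed point at distance less than $\pi/2$. So either the support is a triangle of the required form, or the sum $\xi\cdot g\xi$ has at most one nonzero term. In the second case $\xi\cdot g\xi\ge1/2$ forces $\xi$ to be the midpoint of an edge $v_0v_1$, and $v_2\ne v_0$. If $v_0$ and $v_2$ were not adjacent, the path $v_0v_1v_2$ would be full and $d(\xi,g\xi)$ would be $\pi/2$. So they are adjacent, and the triangle exists.

Since $\xi$ is remote, $v_3\neq v_0$. Since $\Sigma$ is flag of dimension at most 2, $v_3$ is not adjacent to $v_0$. Hence $v_0v_1v_2\cup v_1v_2v_3$ is a full subcomplex. It is a convex lune in $S^2$, with $v_0,v_1,v_2$ an orthonormal basis and $v_3=-v_0$. If $\xi=(a,b,c)$ in this basis, then $g\xi=(-c,a,b)$, and
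\[
\cos d(\xi,g\xi)=ab+bc-ac=\tfrac12-\tfrac12(a-b+c)^2.
\]
This proves the first assertion. It also shows that, if $d(\xi,g\xi)=\pi/3$, then $\xi$ lies on the segment $[m_0,m_1]$, where $m_i$ is the midpoint of $v_iv_{i+1}$.

The segments $[m_i,m_{i+1}]$ form a curve $\gamma$, which depends only on the orbit of $v_0$, and $g$ translates $\gamma$ by $\pi/3$. In the lune, $[m_0,m_1]\cup[m_1,m_2]$ is an arc of the great circle $a-b+c=0$. So $\gamma$ is a local geodesic. The points of $\gamma$ whose support contains $v_i$ form the open arc from $m_{i-2}$ to $m_{i+1}$, which has length $\pi$ and is therefore a geodesic.

Now let $\xi$ and $\eta$ be as in the second assertion. As $\xi\cdot\eta>0$, their supports share a vertex. So they lie on the same curve $\gamma$, and on one such arc. Hence $\eta=g^{\pm1}\xi$. Then $d(g\xi,\eta)$ is $0$ or $2\pi/3$, a contradiction.
\end{proof}

\section{Elliptic cores}\label{S4}

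Let $G_n$ act on a CAT(0) cube complex $X$ of dimension at most 3, and suppose that $\Fix(\mu)\ne\emptyset$. We use the CAT(0) metric. A point $p\in\Fix(\mu)$ is fixed by $P$, so $p_{g\infty}=gp$ defines an equivariant map $\C\to X$. Let $\ell_0$ and $\ell_1$ be the values of $d(p_x,p_y)$ on even and odd edges $[x,y]$, and put $E(p)=\ell_0^2+\ell_1^2$.

\begin{lemma}\label{L41}
The function $E$ attains its minimum on $\Fix(\mu)$.
\end{lemma}

\begin{proof}
Write $\ell_i=d(p,g_ip)$ with $g_0,g_1\in\Gamma$, and let $E_0$ be some value of $E$. Each point of $\Fix(\mu)$ lies in a $\mu$--invariant cube $Q$. If $E\le E_0$ at this point, then the cubical convex hull of $Q\cup g_0Q\cup g_1Q$ is crossed by a bounded number of hyperplanes. So there are finitely many possibilities, up to isomorphism, for this hull together with the restrictions of $\mu$, $g_0$ and $g_1$ to $Q$. Hence the minimum of $E$ on the compact set $Q\cap\Fix(\mu)$ takes only finitely many values that are at most $E_0$.
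\end{proof}

Let $p$ minimize $E$. If $E(p)=0$, then all the $p_x$ coincide and $p$ is a global fixed point. So we assume that $E(p)>0$ and look for a contradiction.

By Lemma~\ref{L21}(1) we have $\ell_0\le2\ell_1$ and $\ell_1\le2\ell_0$. After shifting the numbering of the rows and rescaling the metric, we may assume that $\ell_0=1$ and $\ell_1=t\in[\frac12,1]$. Put $\alpha=\arccos(1/2t)\le\pi/3$.

Let $\Sigma$ be the space of directions at $p$. For $y\in L$, let $\xi_y\in\Sigma$ be the direction of $[p,p_y]$. Angles in $X$ are at most their Euclidean comparison angles, so Lemma~\ref{L21}(1) gives
\begin{equation}\label{Erow}
\sin\tfrac12d(\xi_y,\mu\xi_y)\le
\begin{cases}t/2&\text{if the row of $y$ is even,}\\ 1/(2t)&\text{if the row of $y$ is odd.}\end{cases}
\end{equation}
Suppose that $y'\in L$ is adjacent to $y$ and $\mu y$. By Lemma~\ref{L21}(2), one of $d(\xi_y,\xi_{y'})$ and $d(\mu\xi_y,\xi_{y'})$ is at most $\alpha$, and the other is at most $\arccos(t/2)$. In particular,
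\begin{equation}\label{Eslant}
\cos d(\xi_y,\xi_{y'})+\cos d(\mu\xi_y,\xi_{y'})\ge\frac1{2t}+\frac t2\ge1.
\end{equation}

Suppose that $\mu$ fixes $w\in\Sigma$. Then so does $P$; this is where we use that $n$ is an integer. So $d(w,\xi_y)$ depends only on the row $r$ of $y$ modulo 4. We call it $\phi_r$. By the preceding paragraph, $|\phi_{r+1}-\phi_r|\le\alpha$.

We can move $p$ a short distance in the direction $w$ without leaving $\Fix(\mu)$. The two ends of an even edge correspond to rows 0 and 2, and those of an odd edge to rows 1 and 3. By the first variation formula \cite[II.3.6]{BH}, applied to the two halves of a segment, the right derivative of $\ell_i$ is at most $-\cos\phi_i-\cos\phi_{i+2}$. Since $p$ minimizes $E$,
\begin{equation}\label{Ebal}
\cos\phi_0+\cos\phi_2+t(\cos\phi_1+\cos\phi_3)\le0.
\end{equation}

\begin{lemma}\label{L42}
If $y$ lies in an even row, then $\xi_y$ is remote for $\mu$.
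\end{lemma}

\begin{proof}
We may number the rows so that $y$ is in row 0. Suppose that $\xi=\xi_y$ is not remote. The fixed set of $\mu$ in $\Sigma$ is complete and contains every geodesic of length less than $\pi$ between its points. So it has a point $w$ nearest to $\xi$, and $\phi_0=d(w,\xi)<\pi/2$. In what follows, an angle at $w$ is undefined if $\phi_0=0$ or $\phi_1=0$; the terms containing it then vanish, and the estimates remain valid.

Since $w$ is nearest to $\xi$ and to $\mu\xi$, every $\mu$--fixed direction at $w$ makes an angle of at least $\pi/2$ with both. By Lemma~\ref{L31}, $\angle_w(\xi,\mu\xi)\ge\pi/2$. Then \eqref{Esin} and \eqref{Erow} give
\begin{equation}\label{Ephi0}
\sin\phi_0\le t/\sqrt2,\qquad\text{and so}\qquad\phi_0\le\pi/4.
\end{equation}

Let $y'$ be the point of row 1 adjacent to $y$ and $\mu y$. Put $\eta=\xi_{y'}$ and
\[
\theta=\angle_w(\eta,\mu\eta),\qquad\theta_1=\angle_w(\xi,\eta),\qquad\theta_2=\angle_w(\mu\xi,\eta).
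\]
We have $\phi_1\le\pi/4+\alpha$ and $d(\eta,\mu\eta)\le\pi-2\alpha$. So the triangles used below have perimeter less than $2\pi$. By \eqref{Esin} and \eqref{Erow},
\begin{equation}\label{Ephi1}
2\sin\phi_1\sin(\theta/2)\le1/t.
\end{equation}
We also have
\begin{equation}\label{Etheta}
\cos\theta_1+\cos\theta_2\le2\sin(\theta/2).
\end{equation}
Indeed, $\theta_1+\theta_2\ge\pi/2$, so the left side is at most $\sqrt2$, which suffices if $\theta\ge\pi/2$. If $\theta<\pi/2$, then Lemma~\ref{L31} gives a fixed direction at angle $\theta/2$ from $\eta$, and so $\theta_1,\theta_2\ge\pi/2-\theta/2$.

Now apply \eqref{Ecos} to both terms of \eqref{Eslant}, and use \eqref{Etheta}, \eqref{Ephi1} and \eqref{Ephi0}. We get
\[
1\le2\cos\phi_0\cos\phi_1+\frac{\sin\phi_0}{t}\le2\cos\phi_0\cos\phi_1+\frac1{\sqrt2}.
\]
Hence $\cos\phi_1\ge c$, where $c=(2-\sqrt2)/4$. The same argument for row $-1$ gives $\cos\phi_3\ge c$. Since $\phi_2\le\phi_1+\pi/3$, we have $\cos\phi_2\ge(c-\sqrt3)/2$. As $t\ge\frac12$, the left side of \eqref{Ebal} is at least
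\[
\frac{\sqrt2}2+\frac{c-\sqrt3}2+c=\frac{6+\sqrt2-4\sqrt3}{8}>0.
\]
This is a contradiction.
\end{proof}

\begin{theorem3}
Let $n$ be any integer, and let $\pi_1(M_n)$ act on a CAT(0) cube complex of dimension at most 3. If the element represented by the core of the filling fixes a point, then so does $\pi_1(M_n)$.
\end{theorem3}

\begin{proof}
Suppose that $E(p)>0$ as above. By Lemmas \ref{L42} and \ref{L32}, $d(\xi_y,\mu\xi_y)\ge\pi/3$ in the even rows. By \eqref{Erow}, $t=1$. The two parities now play the same role. So every $\xi_y$ is remote, and $d(\xi_y,\mu\xi_y)=\pi/3$ for all $y\in L$.

By Lemma~\ref{L21}(1), each face of $\mathcal T$ gives an equilateral geodesic triangle in $X$ with one angle equal to $\pi/3$. By the flat triangle lemma \cite[II.2.9]{BH}, all three of its angles are $\pi/3$. So $d(\xi_y,\xi_{y'})=\pi/3$ for all adjacent $y,y'\in L$. Taking $y'$ adjacent to $y$ and $\mu y$, we contradict the second assertion of Lemma~\ref{L32}.
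\end{proof}

\section{Tracks and halfspaces}\label{S5}

We call an integer $n$ \emph{realized} if $|n|\ge5$ and $G_n$ has an action on a CAT(0) cube complex $X$ of dimension at most 3 in which $\mu$ fixes no point. It remains to show that only finitely many integers are realized.

Let $n$ be realized, and fix such an action. By Haglund's theorem \cite{Hg}, after cubical subdivision $\mu$ translates a bi-infinite geodesic of the 1--skeleton of $X$. Triangulate $M_n$ with the core in the 1--skeleton, and let $V$ be the vertex set of the universal cover $\widetilde M_n$. Let $K_\infty$ be the lift of the core translated by $\mu$, oriented in the direction of translation, and put $K_{g\infty}=gK_\infty$. Choose an equivariant map $f\colon V\to X^{(0)}$ that sends the vertices of $K_\infty$ monotonically into the geodesic above.

For each hyperplane $H$, consider the edges of $\widetilde M_n$ whose ends are sent to opposite sides of $H$. Each triangle has zero or two such edges, and we join the two by an arc. The components of the resulting graph are \emph{tracks} in the sense of Dunwoody \cite{Du}. Since $\widetilde M_n$ is simply connected, a track divides $V$ into two sets, which we call its \emph{halfspaces}. Each edge meets finitely many tracks, so each track is cocompact under its stabilizer. A track meets each $K_x$ at most once, and some track $\tau$ meets $K_\infty$. Let $\HH_n$ be the set of translates of the two halfspaces of $\tau$.

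Two subsets $A$ and $B$ of a set \emph{cross} if $A\cap B$, $A\cap B^c$, $A^c\cap B$ and $A^c\cap B^c$ are all nonempty. They are \emph{nested} if one contains the other. For $h\in\HH_n$ put
\[
\bar h=\{x\in\C:\ h\text{ contains a forward ray of }K_x\}.
\]
The map $h\mapsto\bar h$ is equivariant and respects complements. If $\bar h$ meets $\bar k$, then $h$ meets $k$. If $\infty\notin\bar h$, then $h$ either misses $K_\infty$ or meets it in a backward ray. In the second case we call $h$ \emph{pierced}.

A subset of $\C$ \emph{bisects} a tetrahedron of $\mathcal T$ if it contains exactly two of its vertices. When we say that halfspaces bisect a tetrahedron, or that they agree or are nested on a set of cusps, we refer to their images under $h\mapsto\bar h$.

\begin{lemma}\label{L51}
\begin{enumerate}
\item No four members of $\HH_n$ cross pairwise. In particular, for $h\in\HH_n$ and $g\in\Gamma$ there is $j\in\{1,2,3\}$ such that $h$ and $g^jh$ do not cross.
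\item Only finitely many members of $\HH_n$ lie between two given ones.
\item Suppose that $\infty\notin\bar h$. If $h$ is pierced, then $h\subsetneq\mu^6h$. If not, there is no $g\in P$ with $h\subsetneq gh$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two different tracks coming from equal or disjoint hyperplanes can be drawn disjointly, so their halfspaces do not cross. Since $\dim X\le3$, this gives the first part of (1). For the second part, consider $h,gh,g^2h,g^3h$. Only finitely many tracks separate two given vertices, and this gives (2).

If $h$ is pierced and $j>0$, then the vertices of $K_\infty$ show that $h$ and $\mu^jh$ either cross or satisfy $h\subsetneq\mu^jh$. The second holds for some $j\le3$, so $h\subsetneq\mu^6h$. If $h$ misses $K_\infty$ and $h\subsetneq gh$ with $g\in P$, then infinitely many halfspaces $g^jh$ contain $h$ and miss $K_\infty$, which is impossible.
\end{proof}

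\begin{lemma}\label{L52}
For all but finitely many realized $n$, the track $\tau$ is quasiconvex in $\widetilde M_n=\mathbb H^3$.
\end{lemma}

\begin{proof}
The stabilizer of $\tau$ is finitely generated. By the tameness theorem \cite{Ag,CG} and the covering theorem \cite{Ca}, a finitely generated subgroup of $G_n$ is either quasiconvex or commensurable with the fiber group of a fibered finite cover. Suppose that the second case holds. We may take the cover to be regular, with group $G'$ and fibered class $\psi\colon G'\to\Z$.

The track $\tau$ lies within bounded distance of a lifted fiber. No nontrivial power of $\mu$ preserves $\tau$, so $\psi$ is nonzero on $\langle\mu\rangle\cap G'$. Since $\tau$ meets $K_\infty$ once, the vertices far above the fiber lie in one halfspace of $\tau$, and those far below lie in the other. If two $G_n$--conjugates of $\psi$ are not proportional, they map $G'$ onto a lattice in $\R^2$, so the halfspaces of the corresponding translates of $\tau$ cross. Proportional conjugates agree up to sign. By Lemma~\ref{L51}(1), $\psi$ has at most 6 conjugates. So, as a real class, it extends to a subgroup of index at most 6 in $G_n$.

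We obtain a cover $\widehat N\to N$ of degree at most 6 and a class $\psi_n\in H^1(\widehat N;\R)$ that is nonzero on $\partial\widehat N$ and vanishes on all lifts of the slope $n$. On the $i$th boundary torus, $\psi_n$ is $c_i(n)$ times the pullback of the class with $\mu\mapsto1$ and $\lambda\mapsto-n$. Let $d_i$ be the degree of this torus over $\partial N$. If $n'\neq n$ gives the same cover, then
\[
0=\int_{\partial\widehat N}\psi_n\wedge\psi_{n'}=\pm(n-n')\sum_id_i\,c_i(n)\,c_i(n').
\]
So the nonzero vectors $(c_i(n))$ are pairwise orthogonal, and each cover arises from at most 6 integers. There are finitely many such covers.
\end{proof}

\begin{lemma}\label{L53}
Let $F\subset\C-\{\infty\}$ be finite. The following hold for all but finitely many realized $n$.
\begin{enumerate}
\item Each tetrahedron is bisected by only finitely many members of $\HH_n$.
\item If $h\in\HH_n$ is pierced and $z\in PF$, then $\mu^jz\in\bar h$ for $j\ll0$, and $\mu^jz\notin\bar h$ for $j\gg0$.
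\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\tau$ is quasiconvex. If $x\ne y$ are cusps, then $\mu_x$ and $\mu_y$ do not commute in $\Gamma$. The holonomies of the $M_n$ converge to that of $N$ \cite{Th}, so for large $|n|$ these elements do not commute in $G_n$. Then the quasigeodesics $K_x$ and $K_y$ have no common endpoint. We assume this for the edges $[x,y]$ of $\mathcal T$ and for the pairs $(\infty,z)$ with $z\in PF$. These pairs form finitely many orbits.

For (1), take forward rays of the four lines $K_x$ given by the vertices of a tetrahedron, and join their initial points by a finite connected graph. The track of a bisecting halfspace meets this graph or meets two of the rays. The rays have distinct endpoints and the tracks are uniformly quasiconvex. So in both cases the track meets a fixed bounded set, and there are finitely many such tracks.

For (2), a quasiconvex subgroup whose limit set contains a fixed point of $\mu$ contains a nontrivial power of $\mu$. So neither endpoint of $K_\infty$ is a limit point of the track of $h$. Hence all vertices close to the backward endpoint lie in $h$, and none close to the forward endpoint do. The lines $\mu^jK_z$ converge to these two endpoints as $j\to-\infty$ and $j\to+\infty$.
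\end{proof}

\section{Limits of crossing pairs}\label{S6}

Two crossing halfspaces that agree on a large set of cusps play the role of a cross disk in \cite{Li}. We show that they do not occur near a bisected tetrahedron. Let $T_1$ and $T_2$ represent the two orbits of tetrahedra.

\begin{proposition}\label{P61}
There is a finite set $\Omega\subset\C$, containing the vertices of $T_1$ and $T_2$, such that the following holds for all but finitely many realized $n$. If $h,k\in\HH_n$ agree on $\Omega$ and bisect $T_1$ or $T_2$, then they are nested.
\end{proposition}

\begin{proof}
Such halfspaces meet, and so do their complements. So they cross if they are not nested. Suppose that the proposition is false. By the compactness of $2^\C$, there are realized integers $n_i$ of one sign, with $|n_i|\to\infty$, and crossing pairs $h_i,k_i\in\HH_{n_i}$ such that $\bar h_i$ and $\bar k_i$ converge to one set that bisects $T_1$ or $T_2$.

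Let $\mathcal B\subset2^\C$ be the space of sets that bisect some tetrahedron. The group $\Gamma\times\Z/2$ acts on it, the second factor by taking complements. Consider the sets $A\in\mathcal B$ with the following property:
\begin{itemize}
\item[$(*)$] for every finite $F\subset\C$ and all large $i$, two crossing members of $\HH_{n_i}$ both agree with $A$ on $F$.
\end{itemize}
They form a nonempty, closed and invariant subset of $\mathcal B$. Every orbit in $\mathcal B$ meets the compact set of those sets that bisect $T_1$ or $T_2$. So by Zorn's lemma this subset contains a minimal nonempty closed invariant set $\A$. Every orbit in $\A$ is dense in $\A$.

No two members of $\A$ cross, since otherwise $(*)$ would give four pairwise crossing halfspaces. We will also use the following remark. A proper inclusion $A\subsetneq B$ in $\A$ is witnessed by three cusps, one in each of $A$, $B-A$ and $B^c$. If two sets, or two halfspaces, agree with $A$ and $B$ on these cusps and do not cross, then the first is properly contained in the second.

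\begin{claim}\label{C1}
Let $A\in\A$ and $g\in\Gamma$ satisfy $A\subsetneq gA$. Then there is a finite set $F$ such that $h\subsetneq g^6h$ for every $h\in\HH_{n_i}$ that agrees with $A$ on $F$.
\end{claim}

We have $A\subsetneq g^jA$ for $j=1,2,3$. By Lemma~\ref{L51}(1) and the remark, $h\subsetneq g^jh$ for one of these $j$ if $F$ is large enough. This proves the claim.

\begin{claim}\label{C2}
There are no $A,B\in\A$ and $g\in\Gamma$ with $A\subsetneq B$, $A\subsetneq gA$ and $gB\subsetneq B$.
\end{claim}

Otherwise, approximate $A$ and $B$ by crossing pairs in the same $\HH_{n_i}$. Some member $h$ of the first pair does not cross some member $k$ of the second, so $h\subset k$. By Claim~\ref{C1}, $h\subsetneq g^6h$ and $g^6k\subsetneq k$. Then the halfspaces $g^{6j}h$, for $j\geq0$, are distinct and lie between $h$ and $k$. This contradicts Lemma~\ref{L51}(2).

The next claim corresponds to the holonomy argument in \cite[section 5]{Li}.

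\begin{claim}\label{C3}
If $B\in\A$, $g\in\Gamma$ and $B\subsetneq gB$, then $B_\infty=\bigcup_{j\ge0}g^jB$ bisects no tetrahedron.
\end{claim}

Put $B_j=g^jB$, and suppose that $B_\infty$ bisects a tetrahedron. Then $B_\infty\in\A$. By minimality, some $q\in\Gamma\times\Z/2$ takes $B_\infty$ so close to $B_1$ that $B_0\subsetneq qB_\infty\subsetneq B_2$. For large $j$ we also have $B_0\subsetneq qB_j\subsetneq B_2$. So $g^jq$ takes both $B_j$ and $B_\infty$ strictly between $B_j$ and $B_\infty$. It preserves or reverses inclusions, so its square does the same to $B_j$ and $B_\infty$. This square lies in $\Gamma$, which contradicts Claim~\ref{C2}.

\begin{claim}\label{C4}
There are $A\in\A$ and $\nu\in\{\mu,\mu^{-1}\}$ such that $\infty\notin A$, $A\subset\nu A$, and $A$ meets some row of $L$ in a half-line.
\end{claim}

Suppose not. Let $A\in\A$ and $x\notin A$. The sets $A$ and $\mu_xA$ both miss $x$ and do not cross, so they are disjoint or nested. If they are disjoint, $A\cap L_x$ is \emph{thin}, meaning that it contains no two consecutive points of a row. If they are nested, then $A$ meets each row of $L_x$ in the empty set, a half-line or the whole row. By our assumption, $A\cap L_x$ is then a union of rows.

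Choose an edge $[x,y]$ of a tetrahedron bisected by $A$, with $x\notin A$ and $y\in A$. Its link meets both $A$ and $A^c$. By Lemma~\ref{L21}(3), we can label the link $z_0,\dots,z_5$ cyclically so that $\{z_0,z_3\}=\{\mu_x^{\pm1}y\}$ and $\{z_1,z_4\}=\{\mu_y^{\pm1}x\}$. The following are then runs of consecutive points in a row:
\[
\text{in }L_x:\ (z_0,y,z_3),\ (z_1,z_2),\ (z_4,z_5);\qquad
\text{in }L_y:\ (z_1,x,z_4),\ (z_2,z_3),\ (z_5,z_0).
\]
Consider the sets $A\cap L_x$ and $A^c\cap L_y$.
\begin{itemize}
\item If both are thin, then $z_3\notin A$ and $z_1\in A$. So $z_2$ can lie neither in $A$ nor in $A^c$.
\item If both are unions of rows, then $z_3\in A$ and $z_1\notin A$. So $z_2$ lies in both $A$ and $A^c$.
\item If the first is a union of rows and the second is thin, then $z_0,z_3,z_1,z_4\in A$. So the whole link lies in $A$.
\item In the remaining case, the whole link lies in $A^c$, by symmetry.
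\end{itemize}
Each case is impossible, and the claim is proved.

Take $A$ and $\nu$ as in Claim~\ref{C4}, and a row $R_0$ that meets $A$ in a half-line. In $G_{n_i}$ we have $\nu^{|n_i|}=\lambda^{\varepsilon}$, with a sign $\varepsilon$ that does not depend on $i$. If $h\in\HH_{n_i}$ is close enough to $A$, then Claim~\ref{C1} gives $\nu^{6j}h\subset\lambda^{6\varepsilon}h$ for $0\le j\le|n_i|$. In the limit, $\nu^{6j}A\subset\lambda^{6\varepsilon}A$ for all $j\ge0$. The union of the left sides contains $R_0$, so $A$ contains the row $\lambda^{-6\varepsilon}R_0$.

Hence there are adjacent rows $R$ and $R'$ such that $A$ meets $R$ in a half-line, and $A$ misses or contains $R'$. If $A$ misses $R'$, then $\bigcup_{j\ge0}\nu^jA$ contains $R$ and misses $R'$ and $\infty$. If $A$ contains $R'$, then $\bigcup_{j\ge0}\nu^{-j}A^c$ misses $R'$ and contains $R$ and $\infty$. In either case the union bisects a tetrahedron at $\infty$. This contradicts Claim~\ref{C3}.
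\end{proof}

\section{Frontier curves}\label{S7}

Hatcher \cite{Ha} observed that the two ends of an arc of intersection of two surfaces carried by one branched surface count with opposite signs. We now apply a version of this trick to two of the families $\HH_n$.

\begin{proposition}\label{P71}
Only finitely many integers are realized.
\end{proposition}

\begin{proof}
\setcounter{claim}{0}
Suppose that infinitely many are realized. Take $\Omega$ from Proposition~\ref{P61}. For an edge $e$ of $\mathcal T$, let $\Omega_e$ be the union of the sets $g\Omega$ for which $e$ lies in $gT_1$ or $gT_2$. This finite set depends equivariantly on $e$, and it contains the vertices of all tetrahedra around $e$. After discarding finitely many $n$, we have:
\begin{itemize}
\item[$(\dagger)$] if $h,k\in\HH_n$ agree on $\Omega_e$ and bisect a tetrahedron containing $e$, then they are nested.
\end{itemize}
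For a tetrahedron $T$ and for $y\in L$, put
\[
\Omega_T=\bigcup_{e\subset T}\Omega_e,\qquad\Omega_y=\Omega_{[\infty,y]},\qquad\Omega_y^+=\bigcup_{T\supset[\infty,y]}\Omega_T.
\]
Let $P_0=\langle\mu^6,\lambda^6\rangle$, and let $\Omega^*$ be the union of the $\Omega_y^+$ over a set of representatives for $L/P_0$. We may assume that Lemma~\ref{L53} holds with $F=\Omega^*-\{\infty\}$.

If $\infty\notin\bar h$, the \emph{type} of $h$ consists of the set $\{g\bar h\cap\Omega^*:g\in P_0\}$ and the information whether $h$ is pierced. There are finitely many possible types. So we can choose $n>n'$ such that the same types occur in $\HH_n$ and in $\HH_{n'}$.

By a \emph{pair} we mean $(h,h')\in\HH_n\times\HH_{n'}$ with $\infty\notin\bar h\cup\bar h'$. Given a pair, choose $k\in\HH_n$ of the same type as $h'$. For each $y\in L$ there is then a translate $k_y\in P_0k$ that agrees with $h'$ on $\Omega_y^+$. The group $P_0$ acts on $\HH_n$ through $\langle\mu^6\rangle$. So if $k$ is pierced, then $P_0k$ is totally ordered by inclusion, by Lemma~\ref{L51}(3).

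A \emph{frontier edge} of $h$ is a directed edge $(y,y')$ of the lattice $L$ such that $y,y'\in\bar h$ and the third vertex $x'$ of the triangle on its right is not in $\bar h$. It determines the tetrahedron $T=\{\infty,y,y',x'\}$, which $h$ bisects. As a 1--chain, the sum of the frontier edges is the boundary of the sum of the lattice triangles with all vertices in $\bar h$. So at each vertex, equally many frontier edges arrive and leave.

Let $Z=Z(h,h')$ be the set of ends $y$ of frontier edges of $h$ such that $h$ and $h'$ agree on $\Omega_y$. If $y\in Z$, then $h$ and $k_y$ are nested by $(\dagger)$, and so $h$ and $h'$ are nested on $\Omega_y^+$. For a set $W\subset\C$ on which they are nested, let $\sigma(W)$ be $+1$, $0$ or $-1$ according as $\bar h'\cap W$ is larger than, equal to or smaller than $\bar h\cap W$.

We give a frontier edge with tetrahedron $T$ the \emph{weight} $\sigma(\Omega_T)$ if it leaves $Z$, and the weight $-\sigma(\Omega_T)$ if it enters $Z$. If both or neither of its ends are in $Z$, its weight is 0. Let $I$ be the sum of the weights over all $P$--orbits of triples consisting of $h$, $h'$ and a frontier edge of $h$. If a weight is nonzero, then both $h$ and $h'$ bisect $T$. So the sum is finite by Lemma~\ref{L53}(1).

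\begin{claim}\label{D1}
$I=0$.
\end{claim}

Consider all quadruples $(h,h',T,e)$ such that $h\in\HH_n$ bisects $T$, $e$ is an edge of $T$ with exactly one end in $\bar h$, and $h'\in\HH_{n'}$ agrees with $h$ on $\Omega_e$. Order the vertices of $T$ as $(x,y,y',x')$, where $e=[x,y]$ and $y,y'\in\bar h$. Let $\kappa=+1$ if the triangle $y,y',x'$ is clockwise as seen from $x$, and let $\kappa=-1$ otherwise.

Moving $x$ to $\infty$, we identify the $\Gamma$--orbits of quadruples with the $P$--orbits of pairs equipped with a frontier edge and an end $y\in Z$ of that edge. Here $\kappa=+1$ exactly when $y$ is the initial end. Hence $I=\sum\kappa\,\sigma(\Omega_T)$, summed over the orbits of quadruples.

Now replace $h$ and $h'$ by their complements. The ordering becomes $(y,x,x',y')$, which is an even permutation of the old one. So $\kappa$ is unchanged, while $\sigma(\Omega_T)$ changes sign. Thus $I=-I$, and the claim is proved.

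We call a pair \emph{parallel} if $h$ and $h'$ are pierced and are nested on $\Omega_y^+$ for every $y\in L$. Parallel pairs exist: take $h'$ pierced and $h=k$.

\begin{claim}\label{D2}
The orbit of a pair that is not parallel contributes $0$ to $I$.
\end{claim}

Let $Z_0$ be a component of the graph formed by $Z$ and the frontier edges with both ends in $Z$. By Lemma~\ref{L53}(1), $Z_0$ is finite modulo the stabilizer of $(h,h',Z_0)$ in $P$. Modulo this group, equally many frontier edges enter and leave $Z_0$. For each such edge $\sigma(\Omega_T)\ne0$. If these signs are all equal, the weights cancel.

So it suffices to show that the pair is parallel if both signs occur. In that case there are $y_-,y_+\in Z_0$ with $k_{y_-}\subsetneq h\subsetneq k_{y_+}$. By Lemma~\ref{L51}(3), $k$ is pierced. Hence $h'$ and $h$ are pierced too.

Along a path from $y_-$ to $y_+$ in $Z_0$, every $k_y$ is nested with $h$. So there are adjacent $y,y'\in Z_0$ with $k_y\subset h\subset k_{y'}$. As $\Omega_y\subset\Omega_{y'}^+$, both $k_y$ and $k_{y'}$ agree with $h'$ on $\Omega_y$, and so with $h$. The members of the chain $P_0k$ that lie between them also agree with $h$ on $\Omega_y$, so they are nested with $h$ by $(\dagger)$. The other members are contained in $k_y$ or contain $k_{y'}$. Thus $h$ is nested with $k_z$ for every $z\in L$, and the pair is parallel.

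\begin{claim}\label{D3}
The orbit of a parallel pair contributes $-2$ to $I$.
\end{claim}

Put $s=\mu^n\lambda$ and $s'=\mu^{n'}\lambda$. The stabilizers of $h$ and $h'$ in $P$ are $\langle s\rangle$ and $\langle s'\rangle$, so the stabilizer of the pair is trivial. We must therefore add the weights of all frontier edges of $h$. Since $h$ and $h'$ are nested on each $\Omega_y^+$, the weight of $(y,y')$ is $\sigma(\Omega_{y'})-\sigma(\Omega_y)$.

By Lemma~\ref{L53}(2), $\bar h$ contains the far left of each row and misses the far right. So there are finitely many frontier edges modulo $s$, and the algebraic number of frontier edges going up from one row to the next is 1.

Let $y$ be an end of a frontier edge. Then $\bar h$ contains some, but not all, of $\Omega_y-\{\infty\}$. We have $s=\mu^{n-n'}s'$, and $s'$ preserves $\bar h'$. So by Lemma~\ref{L53}(2), $\bar h'$ misses $\Omega_{s^jy}$ for $j\gg0$, and it contains $\Omega_{s^jy}-\{\infty\}$ for $j\ll0$. The translation $s$ preserves $\bar h$ and moves points up by four rows. Hence, along the frontier, $\sigma(\Omega_y)$ is $-1$ in all high rows and $+1$ in all low rows. The frontier is a cycle, so the sum of the weights telescopes to $-2$. This proves the claim.

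Parallel pairs exist, so Claims \ref{D2} and \ref{D3} give $I<0$. This contradicts Claim~\ref{D1}.
\end{proof}

\begin{theorem2}
For all but finitely many integers $n$, every action of $\pi_1(M_n)$ on a CAT(0) cube complex of dimension at most 3 has a global fixed point.
\end{theorem2}

\begin{proof}
By Proposition~\ref{P71}, if $|n|$ is large then $\mu$ fixes a point in every such action. Now apply Theorem~\ref{T3}.
\end{proof}

\begin{theorem1}
For all but finitely many integers $n$, the manifold $M_n$ contains no closed $\pi_1$--injective surface with the 4--plane property.
\end{theorem1}

\begin{proof}
Let $|n|\ge5$ and let $F$ be such a surface. Its preimage in $\widetilde M_n$ is a locally finite family of properly embedded planes. Each plane covers a closed orientable surface in a cover of $M_n$ that is homotopy equivalent to that surface. The surface is nonzero in the homology of the cover, so it bounds no compact region. Hence both sides of each plane contain points arbitrarily far from it.

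Sageev's construction \cite{Sa} (see also \cite{RS}) now gives an action of $G_n$ with unbounded orbits on a CAT(0) cube complex. Its hyperplanes correspond to the planes, and two hyperplanes cross only if their planes meet. By the 4--plane property the complex has dimension at most 3. By Theorem~\ref{T2}, this is possible for only finitely many $n$.
\end{proof}

\end{document}
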